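\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,times}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{ithm}[lemma]{Informal Theorem}

\newcommand{\B}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\from}{\leftarrow}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\Adv}{\operatorname{Adv}}
\newcommand{\Real}{\operatorname{Real}}
\newcommand{\Ideal}{\operatorname{Ideal}}
\newcommand{\win}{\operatorname{win}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\Gen}{\operatorname{Gen}}
\newcommand{\Eval}{\operatorname{Eval}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\SZK}{\mathrm{SZK}}

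\title{Query complexity lower bounds\\ for pseudorandom generators and functions\\ (the hybrid argument is optimal outside SZK)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Security proofs for generators with stretch $\sigma$, and for pseudorandom functions against $Q$ queries, use the hybrid argument and lose a factor polynomial in $\sigma$ or $Q$. We show that for generic assumptions no other black-box construction avoids this loss, and we characterize the decisional assumptions under which it can be avoided.
\begin{itemize}
\item In every black-box proof that turns a one-way permutation on $\ell$ bits into a generator with stretch $\sigma$ and error $\eps$, the reduction makes $\Omega(\frac{\ell}{\eps^2}\lceil\frac{\sigma}{\ell}\rceil^2)$ queries to the distinguisher. This is tight up to a constant factor. It holds for adaptive reductions with $2^{\Omega(\ell)}$ bits of advice and for constructions that make $2^{\Omega(\ell)}$ calls. Analogous bounds hold when one starts from trapdoor permutations, generators or average-case hard functions, and when the goal is a pseudorandom function or multi-challenge encryption. Relative to an oracle, a permutation that is one-way for size $S$ yields no efficient pseudorandom function that is secure for size $S^{1/3+o(1)}$, matching the classical construction.

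\item For an arbitrary decisional assumption with $\ell$-bit challenges and arbitrary, even non-black-box, constructions, we prove a dichotomy for black-box reductions whose advantage is linear in that of the adversary. If one query to a problem in SZK breaks the assumption, then it yields a pseudorandom function whose security loss is independent of $Q$. Otherwise, no generator with stretch $\sigma$ has a reduction with loss at most $\sigma/(60\ell)$.
\end{itemize}
\end{abstract}

\section{Introduction}

We determine when the security loss of the hybrid argument is necessary in constructions of pseudorandom generators and functions.

\subsection{Pseudorandomness from generic primitives}

The Goldreich-Levin theorem \cite{GL89} obtains one pseudorandom bit from a one-way permutation on $\ell$ bits. Its reduction makes $\poly(\ell)/\eps^2$ queries to a distinguisher with advantage $\eps$. Ron-Zewi, Shaltiel and Varma \cite{RSV21} showed that a polynomial dependence on $1/\eps$ cannot be avoided by black-box proofs.

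Most applications need many pseudorandom bits. To get $\sigma$ bits one iterates the permutation \cite{BM84,Yao82} and applies the hybrid argument. This replaces $\eps$ by $\eps/\sigma$ and multiplies the number of queries by $\sigma^2$. For pseudorandom functions \cite{GGM86}, the role of $\sigma$ is played by the number $Q$ of queries of the adversary. As $Q$ may be as large as the adversary's running time, this is the dominant loss, and it is present even for constant $\eps$.

Under the decisional Diffie-Hellman assumption, Naor and Reingold \cite{NR04} constructed pseudorandom functions whose loss does not depend on $Q$. This raises the following question.
\begin{quote}
Is there a construction from a generic primitive whose security proof beats the hybrid argument?
\end{quote}

\subsubsection{Lower bounds on the number of queries}

We follow \cite{RSV21} in allowing the reduction to be adaptive, to call the primitive, and to receive advice that depends on both the primitive and the adversary. Throughout, $M=\lfloor 2^{\ell/20}\rfloor$.

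\begin{definition}[Nonuniform black-box proof for generators]\label{def:bb}
Let $G^{(\cdot)}:\B^r\to\B^{r+\sigma}$ be an oracle procedure, where $\sigma\ge1$, and let $\Red$ be a randomized oracle procedure. The pair $(G,\Red)$ is a \emph{black-box proof with stretch $\sigma$, error $\eps$ and $q$ queries} if for every permutation $f$ of $\B^\ell$ and every $D:\B^{r+\sigma}\to\B$ with
\[ \Pr[D(G^f(U_r))=1]-\Pr[D(U_{r+\sigma})=1]\ge\eps, \]
there is $\alpha\in\B^M$ such that $\Pr_{x\from U_\ell}[\Red^{f,D}(f(x),\alpha)=x]\ge 1/M$, and $\Red$ makes at most $q$ queries to $D$. We require that $r+\sigma$, $1/\eps$, $q$, and the number of calls to $f$ in one execution of $G$ or $\Red$ are all at most $M$. Running times are unrestricted.
\end{definition}

\begin{theorem}[Tight bounds for generators]\label{thm:owp}
Let $\ell$ be sufficiently large and $\eps\le\frac18$. Every black-box proof with stretch $\sigma$, error $\eps$ and $q$ queries has
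\[ q>\frac{\ell}{250\,\eps^2}\left\lceil\frac{\sigma}{4\ell}\right\rceil^2 . \]
Conversely, if $\sigma/\eps\le 2^{\ell/300}$, then there is such a proof with $q=O(\frac{\ell}{\eps^2}\lceil\frac{\sigma}{\ell}\rceil^2)$.
\end{theorem}

The upper bound is the hybrid argument combined with known ideas. The lower bound is the new part, and it is not specific to generators or to one-way permutations.

\begin{ithm}[Other primitives and other goals]\label{ithm:general}
The lower bound of Theorem~\ref{thm:owp} also holds for proofs that start from a trapdoor permutation. If a proof starts from a length-doubling generator, or from an average-case hard Boolean function, then its reduction has advantage at most $O(\eps\ell\sqrt q/\sigma+1/M)$. All these bounds apply to hard-core functions with $\sigma$ bits. They apply with $\sigma=Q-r$ to pseudorandom functions against $Q$ queries and to encryption with $Q$ challenge ciphertexts, where $r$ is the key length.
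\end{ithm}

Theorem~\ref{thm:main} is the formal statement. In particular, every black-box construction of a pseudorandom function from a generator, with a reduction that runs the adversary once, loses a factor $\Omega((Q-r)/\ell)$ in advantage. The construction of \cite{GGM86} loses $Q$ times the input length.

\paragraph{The exact security of pseudorandom functions.}
The proofs in \cite{GL89,BM84,Yao82,GGM86} relativize. Together they give a pseudorandom function of size $\poly(\ell)$ for which a distinguisher of size $s$ and constant advantage yields an inverter of size $s^3\poly(\ell)$ and success probability $1/(s\poly(\ell))$. No relativizing proof improves the exponent $3$. Below, circuit size includes the wires into oracle gates.

\begin{theorem}[The cube root is optimal]\label{thm:oracle}
Let $s$ be a sufficiently large integer and $\ell=\lceil100\log s\rceil$. There are a permutation $f$ of $\B^\ell$ and a Boolean function $D$ such that, for circuits with $f$-gates and $D$-gates:
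\begin{itemize}
\item No circuit of size $s^3/(250\ell)$ inverts $f$ with probability $s^{-5}$.
\item Every keyed function from $\B^\ell$ to $\B$ that is computed by a circuit of size $\sqrt s$ is distinguished from a random function, with advantage $\frac15$, by a circuit of size $O(s\ell)$.
\end{itemize}
\end{theorem}

\paragraph{Comparison to previous work.}
To our knowledge, no earlier lower bound on the number of queries to the distinguisher, for general constructions, grows with the stretch. The bound of \cite{RSV21} is $\eps^{-\Omega(1)}-O(a+\ell)$ for $a$ bits of advice. Lu \cite{Lu09} showed that some loss is unavoidable when generators are built from one-way functions. For generators built from hard functions, Shaltiel and Viola \cite{SV22} list $\Omega(\ell/\eps^2)$ \cite{GSV18} as the only known bound. They note that even $q>1$ is open if the reduction only needs to compute the function with probability $\frac12+\eps$. In that setting Theorem~\ref{thm:main} gives $q=\Omega(\sigma^2/\ell^2)$ for $\eps\ge 5/M$.

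In one respect our model is narrower than those of \cite{RSV21,SV22}: the construction may call the primitive at most $M$ times per seed. This covers all polynomial-time constructions, and also the Nisan-Wigderson generator \cite{NW94} with at most $M$ output bits. We make no claim about generators that read the entire truth table of a hard function.

\subsection{Pseudorandomness from arbitrary assumptions}

The results above leave room for specific assumptions and for constructions that use the code of the primitive. Our second main result addresses both. Here $n$ is a security parameter, ``efficient'' means computable by polynomial-size circuits, and statements are for all sufficiently large $n$.

A \emph{decisional assumption} is a pair $X=(X_0,X_1)$ of efficiently samplable distributions over $\B^{\ell}$, where $\ell=\ell(n)$. Let $\Adv_X(A)=\Pr[A(X_1)=1]-\Pr[A(X_0)=1]$. For $G:\B^r\to\B^m$ with $m\le\poly(n)$, let $\Adv_G(D)=\Pr[D(G(U_r))=1]-\Pr[D(U_m)=1]$.

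\begin{definition}[Security loss]\label{def:loss}
Let $q,L\ge1$. An efficient randomized oracle procedure $R$ that makes at most $q$ queries is a \emph{reduction from $X$ to $G$ with loss $qL$} if there is a negligible $\nu$ such that for every probabilistic $D$,
\[ |\Adv_X(R^D)|\ge|\Adv_G(D)|/L-\nu . \]
Here $D$ may be inefficient, and it uses fresh coins in every query. Reductions for a keyed function against $Q$-query adversaries are defined in the same way. In that case a query of $R$ is a run of the adversary, in which $R$ supplies the function values.
\end{definition}

This is the usual form of a concrete security statement. It places no condition on how $G$ is built from $X$.

\begin{definition}
$X$ is \emph{distinguishable in SZK} if there are a promise problem $(\Pi_Y,\Pi_N)\in\SZK$ and an efficient randomized map $\psi$ such that $\Pr[\psi(X_1)\in\Pi_Y]+\Pr[\psi(X_0)\in\Pi_N]\ge1+1/\poly(n)$.
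\end{definition}

\begin{theorem}[Beating the hybrid argument is equivalent to SZK]\label{thm:szk}
For every decisional assumption $X$, the following are equivalent.
\begin{enumerate}
\item[(a)] There are a function $G$ with stretch $\sigma=m-r$ and a reduction from $X$ to $G$ with loss at most $\sigma/(60\ell)$.
\item[(b)] $X$ is distinguishable in SZK.
\item[(c)] There are an efficient keyed function from $\B^n$ to $\B$ and a polynomial $L$ such that, for every polynomial $Q$, the function has a reduction from $X$ against $Q$-query adversaries with one query and loss $L$.
\end{enumerate}
\end{theorem}

If $X$ says that some length-doubling generator is secure, then the hybrid argument gives loss $O(\lceil\sigma/\ell\rceil)$. The threshold in (a) is therefore optimal up to a constant factor, and going below it allows one to remove the dependence on $Q$ altogether. The theorem also explains why tightly secure pseudorandom functions have been based on assumptions such as Diffie-Hellman and learning with errors \cite{NR04,JKP18}. A reduction as in (c) from any other decisional assumption would be an SZK attack on that assumption.

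\subsection{More related work}

\paragraph{Lower bounds for constructions.}
Gennaro and Trevisan \cite{GT00}, Beimel, Malkin and Mazor \cite{BMM24}, and Alon, Dinur and Venkitasubramaniam \cite{ADV26} bound the number of calls made by the \emph{construction}. The last of these is the closest to ours in technique. It treats pseudorandom functions that make few nonadaptive calls to a generator, and reductions that run the adversary a number of times independent of $Q$. Its adversary compares a random threshold with a consistency score on which the challenge has little effect. Our adversary follows the same principle, with a different score that works for adaptive constructions with exponentially many calls.

\paragraph{Tight reductions.}
Bellare, Boldyreva and Micali \cite{BBM00} showed that the multi-challenge loss is real for some encryption schemes. Meta-reductions \cite{Coron02,BJLS16} rule out tight proofs for schemes with a uniqueness or rerandomization property. We need no such property. Fefferman, Shaltiel, Umans and Viola \cite{FSUV13} studied the consequences of beating the hybrid argument and did so for resamplable functions. Doron, Moshkovitz, Oh and Zuckerman \cite{DMOZ26} do so for a restricted class of distinguishers. Bogdanov and Lee \cite{BL13} connected rerandomization to SZK in the context of homomorphic encryption.

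\subsection*{Open problems}
\begin{enumerate}
\item Do signatures from one-way functions require a loss polynomial in the number of signing queries? A forger outputs much more than one bit, and our argument does not control what it reveals.
\item Does Theorem~\ref{thm:szk} have an analogue for search assumptions, where the number of queries must depend on the adversary's advantage?
\end{enumerate}

\subsection*{Organization of the paper}
Section~\ref{sec:tech} outlines the proofs, and Section~\ref{sec:prelim} lists the tools. Section~\ref{sec:generic} proves the lower bounds for generic primitives and Theorem~\ref{thm:oracle}. Section~\ref{sec:szk} proves Theorem~\ref{thm:szk}. The upper bound of Theorem~\ref{thm:owp} is in Appendix~\ref{app:upper}.

\section{Techniques}\label{sec:tech}

\subsection{A distinguisher that counts corrections}
The obvious distinguisher tests whether $y$ is an output of $G^f$. It is too helpful to the reduction, because changing $f$ at one point can flip its answer. We ask instead \emph{how many} changes to $f$ are needed to make $y$ an output, and call this number the score of $y$. A change is described by $O(\ell)$ bits, so a random $y$ is likely to have score at least $t\approx\sigma/\ell$. Our distinguisher accepts with a probability that decreases linearly, by a total of $\Theta(\eps)$, as the score goes from $0$ to $t$. Scores of this kind are familiar from differential privacy \cite{DL09}. A noisy oracle that is insensitive to a local change in a permutation also appears in \cite{BDV17}.

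Moving the preimage of the challenge changes every score by at most one. A query therefore reveals $O(\eps^2/t^2)$ bits about the preimage, and $\Omega(\ell)$ bits are needed.

\subsection{Handling advice}
Advice breaks this argument, since it may contain a checksum that no small change to $f$ preserves. Following \cite{IK10,CGLQ20}, we instead bound the probability that a reduction without advice solves many independent challenges. We must then analyze one challenge given the transcript of the earlier ones. This is delicate because each answer of $D$ depends on all of $f$.

We show that a random change to $f$ is unlikely to affect the score of any earlier query. A low score has a short certificate, so scores rarely increase. To show that they rarely decrease, we use an encoding argument in the style of Razborov's proof of the switching lemma \cite{Raz95}. Its failure probability is small enough to survive the conditioning.

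\subsection{From corrections to entropy}
For an arbitrary assumption there is no oracle to change. We use the score $\log(1/\lambda(y))$, where $\lambda$ mixes the output distribution of $G$ with the distribution of the reduction's own queries. Since there are only $2^\ell$ challenges, the average score of a query is within $O(\ell)$ of the entropy of that query given the challenge. Thus a reduction with small loss makes queries whose entropy tells $X_0$ from $X_1$, and comparing entropies is in SZK. For the converse we turn an entropy gap into stretch as in \cite{HILL99}, and use one challenge for a whole level of the tree of \cite{GGM86}, as in \cite{NR04}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, $U_n$ is uniform over $\B^n$, $H$ is Shannon entropy, and $h_2$ is the binary entropy function. Distance between distributions means statistical distance. We use three standard facts.
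\begin{itemize}
\item \emph{Hoeffding's inequality.} A sum of $k$ independent variables in $[0,u]$ deviates from its mean by $d$ or more with probability at most $2\exp(-2d^2/(ku^2))$.
\item \emph{Gibbs' inequality.} For distributions $\eta$ and $\lambda$, $\Exp_{y\from\eta}\log(1/\lambda(y))\ge H(\eta)$.
\item \emph{The leftover hash lemma} \cite{HILL99}. If $V$ has min-entropy $j+d$ and $g$ is a pairwise independent hash function into $\B^j$, then $(g,g(V))$ is $2^{-d/2}$-close to $(g,U_j)$.
\end{itemize}

\subsection{Adaptive queries to biased coins}

\begin{lemma}\label{lem:coins}
Let a randomized procedure make at most $q$ adaptive queries to a function $D$ whose values are independent bits. Let $P$ and $P'$ be the distributions of its transcript when $\Pr[D(y)=1]$ equals $p(y)$ and $p'(y)$, respectively. Suppose that $p(y),p'(y)\in[\frac14,\frac34]$ and $|p(y)-p'(y)|\le\Delta$ for all $y$, and that $\kappa\ge16q\Delta^2/3$. Then $P(E)\le\sqrt{e^\kappa P'(E)}$ for every event $E$. If $\kappa\le1$, then $P$ and $P'$ are $\sqrt{\kappa/2}$-close.
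\end{lemma}

\begin{proof}
We may assume that no query is repeated. For one answer,
\[ \frac{p^2}{p'}+\frac{(1-p)^2}{1-p'}=1+\frac{(p-p')^2}{p'(1-p')}\le1+\frac{16\Delta^2}{3}. \]
Summing over the answers from last to first gives $\sum_\tau P(\tau)^2/P'(\tau)\le e^\kappa$. By Cauchy-Schwarz, $P(E)^2\le e^\kappa P'(E)$ and $\sum_\tau|P(\tau)-P'(\tau)|\le\sqrt{e^\kappa-1}$. Finally, $e^\kappa-1\le2\kappa$ for $\kappa\le1$.
\end{proof}

\subsection{Statistical zero knowledge}
We identify a circuit with its output distribution on a uniform input.

\begin{theorem}[\cite{GV99}]\label{thm:ED}
The promise problem whose instances are pairs of circuits $(A,B)$, with yes-instances $H(A)\ge H(B)+1$ and no-instances $H(B)\ge H(A)+1$, is in $\SZK$.
\end{theorem}

\begin{theorem}[\cite{SaV03}]\label{thm:SD}
For every promise problem in $\SZK$ there is a polynomial-time map that takes an instance and $1^n$ and outputs two circuits $A_0,A_1$. Their distance is at least $1-2^{-n}$ on yes-instances and at most $2^{-n}$ on no-instances.
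\end{theorem}

\section{Query complexity lower bounds for generic primitives}\label{sec:generic}

In this section $\ell$ is sufficiently large and $N=2^\ell$, so that $N\ge M^{20}$.

\subsection{The model for black-box proofs}

We consider four primitives. For each one we specify its instances $f$ and the \emph{success} of a reduction. The reduction has oracle access to $f$ in the first three cases only.
\begin{itemize}
\item \emph{One-way permutation.} Here $f$ permutes $\B^\ell$. Success is the probability of finding $x$ given $f(x)$, for uniform $x$.
\item \emph{Trapdoor permutation.} Here $f=(\Gen,\Eval,\Inv)$ acts on $\ell$-bit strings, and $\Inv(sk,\cdot)$ is the inverse of the permutation $\Eval(\Gen(sk),\cdot)$. Success is the probability of finding $x$ given $pk=\Gen(sk)$ and $\Eval(pk,x)$, for uniform $sk$ and $x$.
\item \emph{Generator.} Here $f:\B^\ell\to\B^{2\ell}$. Success is the absolute advantage in distinguishing $f(U_\ell)$ from $U_{2\ell}$.
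\item \emph{Hard function.} Here $f:\B^\ell\to\B$. Success is $2\Pr[\Red(z)=f(z)]-1$, for uniform $z$.
\end{itemize}
The next definition captures the goals.

\begin{definition}[Task]\label{def:task}
Let $1\le\sigma\le M$ be an integer and let $Y$ be a set of size at most $2^M$. A \emph{task with gap $\sigma$} assigns to every instance $f$ a set $V_f\subseteq Y$ and distributions $\Real_f,\Ideal_f$ over $Y$, such that:
\begin{enumerate}
\item $\Real_f$ is supported on $V_f$.
\item $\Ideal_f(V_{f'})\le2^{-\sigma}$ for all instances $f,f'$.
\item For every $y\in V_f$ there is a set of at most $M$ calls to $f$ such that $y\in V_{f'}$ whenever $f'$ answers these calls as $f$ does.
\end{enumerate}
The \emph{advantage} of $D:Y\to\B$ is $\Pr[D(\Real_f)=1]-\Pr[D(\Ideal_f)=1]$.
\end{definition}

The following are tasks, provided that $y$ has at most $M$ bits and that checking $y$, given the seed or key, takes at most $M$ calls to $f$.
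\begin{itemize}
\item \emph{Generators.} $\Real_f=G^f(U_r)$, $\Ideal_f=U_{r+\sigma}$, and $V_f$ is the image of $G^f$.
\item \emph{Pseudorandom functions.} The values of a keyed function on $Q$ fixed inputs form a generator with stretch at least $Q-r$. Evaluating $D$ on these values is a $Q$-query adversary.
\item \emph{Hard-core functions.} Let $F^f(x)$ determine the $\sigma$-bit string $h^f(x)$, for every $f$. Take $\Real_f=(F^f(x),h^f(x))$ and $\Ideal_f=(F^f(x),U_\sigma)$ for uniform $x$, and let $V_f$ be the support of $\Real_f$.
\item \emph{Encryption with $Q$ challenges.} Consider a private-key or public-key scheme with $r$-bit decryption keys and deterministic, perfectly correct decryption. Let $y=(u,c_1,\ldots,c_Q)$ for uniform $u\in\B^Q$, where $c_j$ encrypts $u_j$ in $\Real_f$ and encrypts $0$ in $\Ideal_f$. Put $y$ in $V_f$ if some key decrypts every $c_j$ to $u_j$. In $\Ideal_f$ the string $u$ is independent of the ciphertexts, so the gap is $Q-r$.
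\end{itemize}

\subsection{Precise statement of the lower bounds}

\begin{theorem}\label{thm:main}
Fix one of the four primitives, a task with gap $\sigma$, and $1/M\le\eps\le\frac18$. Let $t=\lceil\sigma/(4\ell)\rceil$. Let $\Red$ be a randomized reduction that takes $M$ bits of advice, makes at most $M$ calls to $f$, and makes $q\le M$ queries to $D$. There are an instance $f$ and a function $D$ with advantage at least $\eps$ such that for every advice string:
\begin{enumerate}
\item For one-way and trapdoor permutations, if $q\le\ell t^2/(250\eps^2)$, then the success of $\Red$ is less than $1/M$.
\item For generators and hard functions, the success of $\Red$ is at most $14\eps\sqrt q/t+5/M$.
\end{enumerate}
\end{theorem}

The lower bound of Theorem~\ref{thm:owp} is item 1 for the task of generators.

\subsection{The distinguisher}

Let $I=\B^\ell\cup\{*\}$, and let $\Omega$ be the set of all families $O=(\pi_i)_{i\in I}$ of permutations of $\B^\ell$. Fix distinct $i_1,i_2\in I$. A family $O$ defines an instance $f_O$ of each primitive:
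\begin{itemize}
\item One-way permutation: $f_O=\pi_*$.
\item Trapdoor permutation: $\Gen=\pi_*$, $\Eval(pk,x)=\pi_{pk}(x)$, and $\Inv(sk,z)=\pi^{-1}_{\pi_*(sk)}(z)$.
\item Generator: $f_O(x)=(\pi_{i_1}(x),\pi_{i_2}(x))$.
\item Hard function: $f_O(z)$ is the first bit of $\pi_*^{-1}(z)$.
\end{itemize}
A \emph{position} is a pair $(i,x)$. A \emph{probe} asks for $\pi_i(x)$ (a forward probe) or for $\pi_i^{-1}(z)$ (an inverse probe), and so reveals the value of $O$ at one position. A call to $f_O$ takes at most two probes.

A set $E\subseteq\Omega$ is \emph{certifiable} if every $O\in E$ has a \emph{certificate}: a set of at most $2M$ positions such that every family that agrees with $O$ on these positions is in $E$. Write $V_O$ for $V_{f_O}$. By Definition~\ref{def:task}, the set $\{O:y\in V_O\}$ is certifiable for every $y$.

A \emph{swap} is a triple $\mu=(i,x,x')$, where $x=x'$ is allowed. The family $O^\mu$ is obtained from $O$ by exchanging $\pi_i(x)$ and $\pi_i(x')$.

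\begin{definition}
The \emph{score} $\Phi_O(y)$ is the least number of swaps that turn $O$ into a family $O'$ with $y\in V_{O'}$, or $t$ if this cannot be done with fewer than $t$ swaps. Let
\[ p_O(y)=\tfrac14+4\eps\left(1-\Phi_O(y)/t\right). \]
In the experiment $D\from\cD_O$, the values $D(y)$ are independent bits with $\Pr[D(y)=1]=p_O(y)$.
\end{definition}

Note that $p_O(y)\in[\frac14,\frac34]$. A swap is its own inverse, so it changes each score by at most one. Hence
\begin{equation}\label{eq:lip}
|p_{O^\mu}(y)-p_O(y)|\le4\eps/t\qquad\text{for all }O,\mu,y .
\end{equation}

\begin{claim}\label{clm:adv}
Let $t=\lceil\sigma/(4\ell)\rceil$. If $\Real$ is supported on $V_O$, and $\Ideal(V_{O'})\le2^{-\sigma}$ for every $O'$, then $\Exp\,p_O(\Real)-\Exp\,p_O(\Ideal)\ge2\eps$.
\end{claim}

\begin{proof}
The first expectation is $\frac14+4\eps$. There are $|I|N^2\le N^4$ swaps, including trivial ones. So at most $N^{4(t-1)}\le2^{\sigma-1}$ families are within $t-1$ swaps of $O$. By a union bound, $\Pr[\Phi_O(\Ideal)<t]\le\frac12$. The second expectation is therefore at most $\frac14+2\eps$.
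\end{proof}

\begin{lemma}[Main lemma]\label{lem:main}
Let $|Y|\le2^M$, and let $(V_O)_{O\in\Omega}$ be any subsets of $Y$ such that $\{O:y\in V_O\}$ is certifiable for every $y$. Let $1\le t\le M$ be an integer and $0<\eps\le\frac18$. Let $\Red$ be as in Theorem~\ref{thm:main}, but without advice. With probability at least $1-2^{2-M^2}$ over $O\from\Omega$ and $D\from\cD_O$, the success of $\Red$ on $f_O$ and $D$ obeys the bounds of Theorem~\ref{thm:main}.
\end{lemma}

Both Theorem~\ref{thm:main} and Theorem~\ref{thm:oracle} follow from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $O\from\Omega$ and $D\from\cD_O$. By Claim~\ref{clm:adv}, the expected advantage of $D$ is at least $2\eps$. The advantage is at most $1$, so it is at least $\eps$ with probability at least $\eps\ge1/M$. By Lemma~\ref{lem:main}, some advice string violates the bounds with probability at most $2^M\cdot2^{2-M^2}<1/M$. Hence a suitable pair $(f_O,D)$ exists.
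\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Here $M\ge s^5$. Let $Y$ consist of the triples $(F,v,\omega)$ of $s$-bit strings. Put $(F,v,\omega)$ in $V_O$ if $F$ describes a circuit of size at most $\sqrt s$ with $f$-gates that computes a keyed function on $\B^\ell$, and if, for $f=\pi_*$ and some key, $v$ lists its values on the first $s$ inputs. Membership has certificates of size $s^{3/2}$. Take $\eps=\frac18$, $\sigma=\lceil s/2\rceil$ and $t=\lceil\sigma/(4\ell)\rceil\ge s/(8\ell)$. Choose $O\from\Omega$ and $D\from\cD_O$.

A circuit of size $s^3/(250\ell)$ has a description of at most $M$ bits. A $D$-gate has $3s$ input wires, so the number of $D$-gates is at most $s^2/(250\ell)\le\ell t^2/(250\eps^2)$. By Lemma~\ref{lem:main} and a union bound, the first item holds with probability $1-o(1)$.

The value $p_O(F,v,\omega)$ does not depend on $\omega$. By Hoeffding's inequality and a union bound over the $2^{2s}$ pairs $(F,v)$, with probability $1-o(1)$ every average $\Exp_\omega D(F,v,\omega)$ is within $0.01$ of this value. Fix $O$ and $D$ for which both events occur.

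A circuit $F$ of size $\sqrt s$ has no $D$-gates, and its key has at most $\sqrt s$ bits. Consider the adversary that reads the first $s$ values $v$ of its oracle and outputs $D(F,v,\omega)$ for a uniform $\omega$. For uniform $v$, the triple lies in any given $V_{O'}$ with probability at most $2^{\sqrt s-s}\le2^{-\sigma}$. By Claim~\ref{clm:adv}, the advantage is at least $\frac14-0.02>\frac15$. We can fix $\omega$ by averaging, and the resulting circuit has size $O(s\ell)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:main}}

A \emph{trial} samples a challenge, runs $\Red$, and checks the answer. It \emph{wins} if $\Red$ finds the preimage, or correctly says which of the two equally likely distributions the challenge came from, or predicts $f_O(z)$, according to the primitive. A trial makes at most $3M$ probes and $q$ queries to $D$. Let $\win(O,D)$ be its winning probability. Set $\gamma=4M^{-10}$.

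\begin{definition}
A distribution $\nu$ over $\Omega$ is \emph{stable} if the following holds for every $i\in I$. For $O\from\nu$, independent uniform $x,x'$, and $\mu=(i,x,x')$, the pairs $(O,\mu)$ and $(O^\mu,\mu)$ are $\gamma$-close.
\end{definition}

Let $\delta=M^{-2}$ for the two kinds of permutations, where we assume that $q\le\ell t^2/(250\eps^2)$. For generators and hard functions, let $\delta=\frac12(1+14\eps\sqrt q/t+M^{-2})$.

\begin{lemma}[One trial]\label{lem:one}
Let $\nu$ be stable, $O\from\nu$ and $D\from\cD_O$. For every reduction with at most $M$ calls to $f$ and at most $q$ queries to $D$, a trial wins with probability at most $\delta$.
\end{lemma}

\begin{lemma}[Scores are rarely affected by a swap]\label{lem:good}
Call $O$ \emph{good} if for every $y\in Y$ and $i\in I$,
\[ \Pr_{x,x'}\big[\Phi_{O^{(i,x,x')}}(y)\ne\Phi_O(y)\big]\le2M^{-14}. \]
A uniform $O$ is good with probability at least $1-2^{-M^4}$.
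\end{lemma}

We first derive the main lemma from these two.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Assume $\delta\le1$, since otherwise the claimed bound exceeds $1$. Choose $O\from\Omega$ and $D\from\cD_O$, and run $K=M^3$ trials with independent coins. The probability that all of them win is $\Exp[\win(O,D)^K]$.

Let $\tau$ be the transcript of the first $j<K$ trials: their coins, probes, queries and answers. Given $\tau$, the distribution $\nu_\tau$ of $O$ is proportional to
\[ w(O)=\mathbf 1[O\text{ agrees with the probes in }\tau]\cdot\prod_{y}p_O(y)^{b_y}(1-p_O(y))^{1-b_y}. \]
The product is over the distinct queries $y$ in $\tau$, and $b_y$ is the answer to $y$. Given both $\tau$ and $O$, the other values of $D$ are still distributed as in $\cD_O$.

Fix $i$, and let $\mu=(i,x,x')$ be uniform. The transcript has at most $3M^4$ probes and $M^4$ queries. If $w(O)>0$, and $\mu$ avoids the probed positions and preserves the scores of the queries, then $w(O^\mu)=w(O)$. So for every good $O$ in the support of $\nu_\tau$,
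\[ \Pr_\mu[w(O^\mu)\ne w(O)]\le6M^4/N+2M^{-10}\le3M^{-10}. \]
The distance between $(O,\mu)$ and $(O^\mu,\mu)$ is
\[ \Exp_\mu\sum_O\max\{0,\nu_\tau(O)-\nu_\tau(O^\mu)\}\le\Pr_{O\from\nu_\tau,\,\mu}[w(O^\mu)\ne w(O)]\le3M^{-10}+\nu_\tau(\text{not good}). \]
Thus $\nu_\tau$ is stable whenever $\nu_\tau(\text{not good})\le M^{-10}$. By Lemma~\ref{lem:good} and Markov's inequality, this fails with probability at most $M^{10}2^{-M^4}$ over $\tau$.

If $\nu_\tau$ is stable, apply Lemma~\ref{lem:one} to $\Red$ with the answers $b_y$ hardwired. It shows that the next trial wins with probability at most $\delta$, given $\tau$. By induction on $j$,
\[ \Exp[\win(O,D)^K]\le\delta^K+KM^{10}2^{-M^4}\le2\delta^K, \]
where the last step uses $\delta\ge M^{-2}$. Markov's inequality now gives
\[ \Pr[\win(O,D)>(1+1/M)\delta]\le2(1+1/M)^{-K}\le2^{1-M^2}. \]
For permutations, $(1+1/M)\delta<1/M$. For the other two primitives, $2(1+1/M)\delta-1\le14\eps\sqrt q/t+5/M$. For generators we also apply the argument to the negation of $\Red$, which bounds the absolute advantage.
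\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:good}}

For $0\le j<t$, let $E_{y,j}=\{O:\Phi_O(y)\le j\}$.

\begin{claim}\label{clm:cert}
$E_{y,j}$ is certifiable.
\end{claim}

\begin{proof}
Let $O\in E_{y,j}$. Fix a sequence of at most $j$ swaps that takes $O$ to a family $O'$ with $y\in V_{O'}$, and let $C$ be a certificate for $y\in V_{O'}$. The sequence replaces each $\pi_i$ by $\pi_i\circ\rho_i$, where the permutation $\rho_i$ depends only on the swaps. Suppose that $\tilde O$ agrees with $O$ on $\{(i,\rho_i(x)):(i,x)\in C\}$. Then the same swaps take $\tilde O$ to a family that agrees with $O'$ on $C$. Hence $\tilde O\in E_{y,j}$.
\end{proof}

\begin{claim}\label{clm:encode}
Let $E$ be certifiable, let $i\in I$, and let $k=\lfloor M^5/24\rfloor$. Let $B$ be the set of $O\notin E$ for which more than $M^6N$ pairs $(x,x')$ satisfy $O^{(i,x,x')}\in E$. Then $|B|\le2^{-k}|\Omega|$.
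\end{claim}

\begin{proof}
Fix one ordered certificate for every member of $E$. All swaps in this proof are at index $i$, and we identify them with ordered pairs of points.

For $O\in B$, choose swaps $\mu_1,\ldots,\mu_k$ one after another, so that $O^{\mu_j}\in E$ and, for every $j'<j$, the swap $\mu_j$ avoids the points of $\mu_{j'}$ and the certificate of $O^{\mu_{j'}}$. At most $k(2M+2)\le M^6/4$ points are ever forbidden, and they exclude at most $M^6N/2$ pairs. So there are at least $(M^6N/2)^k$ such sequences.

The swaps in a sequence are disjoint, so they commute. For $J\subseteq[k]$, let $O^J$ be the result of applying those indexed by $J$. If $J$ is nonempty, then $O^J\in E$. Indeed, for $j=\min J$, the family $O^J$ agrees with $O^{\mu_j}$ on the certificate of the latter.

We encode $(O,\mu_1,\ldots,\mu_k)$ by $O^{[k]}$ and $k$ records. Start with $J=[k]$. While $J$ is nonempty, the certificate of $O^J$ contains a position $(i,x)$ with $x$ a point of some $\mu_j$, $j\in J$. Otherwise $O$ would agree with $O^J$ on the certificate, and would be in $E$. Record the place of $(i,x)$ in the certificate, the other point of $\mu_j$, the order of the two points, and $j$. Then remove $j$ from $J$.

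Given $O^J$ and this record, one recovers $\mu_j$ and $O^{J\setminus\{j\}}$. The encoding is therefore injective. A record takes at most $4kMN$ values, so $|B|(M^6N/2)^k\le|\Omega|(4kMN)^k$. The claim follows since $8k/M^5\le\frac12$.
\end{proof}

Apply Claim~\ref{clm:encode} to every $E_{y,j}$ and every $i$. The union of the resulting sets $B$ has density at most $2^M\cdot M\cdot(N+1)\cdot2^{-k}\le2^{-M^4}$. Let $O$ be outside this union, and let $j=\Phi_O(y)$.

A swap can increase the score only if $j<t$ and it meets the certificate of $O$ in $E_{y,j}$. This has probability at most $4M/N$. It decreases the score only if $j\ge1$ and it moves $O$ into $E_{y,j-1}$. This has probability at most $M^6/N$. The sum is at most $2M^{-14}$, so $O$ is good. \qed

\subsubsection{Proof of Lemma~\ref{lem:one}}

Let $\kappa=86q\eps^2/t^2$. By \eqref{eq:lip}, Lemma~\ref{lem:coins} applies to $\cD_{O^\mu}$ and $\cD_O$ with this $\kappa$. For permutations, the assumption on $q$ gives $\kappa\le0.344\,\ell\le\frac12\ln N$. For the other two primitives we may assume $14\eps\sqrt q/t<1$, since otherwise $\delta\ge1$. Then $\kappa<1$. In all cases $e^\kappa\le\sqrt N$.

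\begin{claim}\label{clm:invert}
Fix $i\in I$. Let $A$ be a randomized procedure that makes at most $q$ queries to $D$ and at most $3M$ probes, none of them an inverse probe to $\pi_i$. For $O\from\nu$, $D\from\cD_O$ and uniform $x$, the probability that $A$ on input $\pi_i(x)$ probes the position $(i,x)$ is at most $M^{-3}$.
\end{claim}

\begin{proof}
Let $x'$ be uniform and independent, and let $\mu=(i,x,x')$. Let $h(O,z,\mu)$ be the probability, over $D\from\cD_O$ and the coins, that $A$ on input $z$ probes $(i,x)$ without having probed $(i,x')$ earlier. The run on input $\pi_i(x)$ is independent of $x'$. So the probability in the claim is at most $\Exp\,h(O,\pi_i(x),\mu)+3M/N$.

The family $O^\mu$ has the value $\pi_i(x')$ at position $(i,x)$. By stability,
\[ \Exp\,h(O,\pi_i(x),\mu)\le\gamma+\Exp\,h(O^\mu,\pi_i(x'),\mu). \]
Now fix $O$, $\mu$ and $z$, and stop $A$ when it first asks to probe $(i,x)$ or $(i,x')$. Until then, $O$ and $O^\mu$ answer all probes identically. The two stopped runs thus differ only in the distribution of $D$, and Lemma~\ref{lem:coins} gives $h(O^\mu,z,\mu)\le\sqrt{e^\kappa h(O,z,\mu)}$.

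Finally, the run with oracle $O$ and input $\pi_i(x')$ is independent of $x$. Hence $\Exp\,h(O,\pi_i(x'),\mu)\le3M/N$. By concavity of the square root, the probability in the claim is at most
\[ \frac{3M}{N}+\gamma+\sqrt{\frac{3Me^\kappa}{N}}\le3M^{-19}+4M^{-10}+\sqrt{3M^{-9}}\le M^{-3}.\qedhere \]
\end{proof}

\paragraph{One-way permutations.}
Let $A$ run the reduction and then probe $\pi_*$ at its output. Apply Claim~\ref{clm:invert} with $i=*$.

\paragraph{Trapdoor permutations.}
The challenge $(pk,z)$ is uniform and independent of $O$. Let $A$ run the reduction and then probe $\pi_{pk}$ at its output. No inverse probe to $\pi_*$ is ever made. By Claim~\ref{clm:invert} with $i=*$, treating $z$ as coins, some probe to $\pi_*$ returns $pk$ with probability at most $M^{-3}$.

Next fix $pk$, and halt $A$ as soon as a probe to $\pi_*$ returns $pk$. The halted procedure makes no inverse probe to $\pi_{pk}$. By Claim~\ref{clm:invert} with $i=pk$, it probes $\pi_{pk}$ at $\pi_{pk}^{-1}(z)$ with probability at most $M^{-3}$. So the trial wins with probability at most $2M^{-3}\le\delta$.

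\paragraph{Generators.}
Let $\acc(O,c)$ be the probability, over $D\from\cD_O$ and the coins, that the reduction accepts the challenge $c$. For uniform $x,x'$, let $\mu=(i_2,x,x')$ and $c=(\pi_{i_1}(x),\pi_{i_2}(x'))$. Given $O$, the string $c$ is uniform. So a uniform challenge is accepted with probability $\Exp\,\acc(O,c)$. A pseudorandom challenge is accepted with probability $\Exp\,\acc(O,f_O(x))$. By stability this is within $\gamma$ of $\Exp\,\acc(O^\mu,f_{O^\mu}(x))=\Exp\,\acc(O^\mu,c)$.

Fix $O$ and $\mu$, and stop the reduction when it first calls $f$ at $x$ or $x'$. By Lemma~\ref{lem:coins}, the stopped runs under $O$ and $O^\mu$ are $\sqrt{\kappa/2}$-close. Hence
\[ |\acc(O^\mu,c)-\acc(O,c)|\le\sqrt{\kappa/2}+\Pr[\text{the run under $O$ is stopped}]. \]
A stopped run is about to invert $\pi_{i_1}$ on the first half of $c$, or $\pi_{i_2}$ on the second half. The other half can be treated as coins, so by Claim~\ref{clm:invert} the last term averages to at most $2M^{-3}$. The advantage is therefore at most $\gamma+2M^{-3}+\sqrt{\kappa/2}\le M^{-2}+7\eps\sqrt q/t$, and the trial wins with probability at most $\delta$.

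\paragraph{Hard functions.}
The reduction makes no probes. It receives $\pi_*(x)$ and must output the first bit of $x$. Let $\mu=(*,x,x')$. By stability, at an additive cost of $\gamma$ we may give it $\pi_*(x')$ and $D\from\cD_{O^\mu}$ instead. By Lemma~\ref{lem:coins}, at a further cost of $\sqrt{\kappa/2}$ we may replace $\cD_{O^\mu}$ by $\cD_O$. Its view is now independent of $x$. So the trial wins with probability at most $\frac12+\gamma+\sqrt{\kappa/2}\le\delta$. \qed

\section{Security loss under arbitrary assumptions}\label{sec:szk}

We prove Theorem~\ref{thm:szk} through an intermediate notion.

\begin{definition}
$X$ has an \emph{entropy gap} if there is an efficient circuit $C(z,\omega)$ such that the function $h(z)=H(C(z,U))$ satisfies $|\Exp\,h(X_1)-\Exp\,h(X_0)|\ge1/\poly(n)$.
\end{definition}

\begin{lemma}\label{lem:togap}
Condition (a) of Theorem~\ref{thm:szk} implies that $X$ has an entropy gap.
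\end{lemma}

\begin{lemma}\label{lem:toprf}
If $X$ has an entropy gap, then condition (c) of Theorem~\ref{thm:szk} holds.
\end{lemma}

\begin{lemma}\label{lem:gapszk}
$X$ has an entropy gap if and only if it is distinguishable in SZK.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:szk}]
Given the three lemmas, it remains to show that (c) implies (a). Let $r$ be the key length, and let $G$ output the values of the function on its first $Q=r+\lceil60\ell L\rceil$ inputs. A distinguisher for $G$ is a $Q$-query adversary. So $G$ has a reduction with loss $L\le(Q-r)/(60\ell)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:togap}}

By adding dummy queries, we may assume that $R$ makes exactly $q$ queries, that $q$ is a power of two, and that $\sigma\ge30qL\ell$.

A \emph{blind run} on input $z$ runs $R(z)$ and answers its queries $y_1,\ldots,y_q$ with independent uniform signs $b_1,\ldots,b_q$, where $+1$ means acceptance. Let $o\in\B$ be its output. Choose $i\from[q]$, and set $y=y_i$ and $c=o\cdot b_i\in\{-1,0,1\}$. We write $\Exp_z$ and $\Pr_z$ for this experiment. For $s\in\{-1,1\}$, let $W_s(z)$ be $y$ if $c=s$, and a special symbol otherwise. Define
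\[ g_0=\big|\Exp_{z\from X_1}\Exp_z[o]-\Exp_{z\from X_0}\Exp_z[o]\big|,\qquad g_s=\big|\Exp_{z\from X_1}H(W_s(z))-\Exp_{z\from X_0}H(W_s(z))\big| . \]
Each $W_s(z)$ is efficiently samplable, so $g_1$ and $g_{-1}$ are entropy gaps if they are noticeable. The same holds for $g_0$: fix the coins of the blind run by averaging, and output a uniform bit if it accepts and $0$ otherwise. We show that one of the three is noticeable.

Define a distribution $\lambda$ over $\B^m$, and a score $\Lambda$, by
\[ \lambda(v)=\frac13\Big(\Pr[G(U_r)=v]+2^{-m}+2^{-\ell}\sum_{z\in\B^\ell}\Pr\nolimits_z[y=v]\Big),\qquad\Lambda(v)=\log\frac1{\lambda(v)}\in[0,m+2]. \]
Let $\theta=1/(2q(m+2))$, and let $D$ accept $v$ with probability $\frac12\big(1-\theta\Lambda(v)/(m+2)\big)$.

\begin{claim}\label{clm:advB}
$\Adv_G(D)\ge\theta(\sigma-2)/(2(m+2))$.
\end{claim}

\begin{proof}
By Gibbs' inequality, $\Exp\,\Lambda(U_m)\ge m$. By the first term of $\lambda$, $\Exp\,\Lambda(G(U_r))\le H(G(U_r))+\log3\le r+2$.
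\end{proof}

\begin{claim}\label{clm:entropy}
For every $z$ and $s\in\{-1,1\}$, we have $-1\le\Exp_z[\mathbf 1[c=s]\Lambda(y)]-H(W_s(z))\le\ell+2$.
\end{claim}

\begin{proof}
Let $p=\Pr_z[c=s]$. If $p=0$, both terms vanish. Otherwise let $\eta$ be the distribution of $y$ given $c=s$. Then $H(W_s(z))=h_2(p)+pH(\eta)$, and the expectation in the claim equals $p\,\Exp\,\Lambda(\eta)$. The lower bound follows from Gibbs' inequality. For the upper bound, $\lambda(v)\ge2^{-\ell}p\,\eta(v)/3$ for all $v$. Therefore $p\,\Exp\,\Lambda(\eta)\le pH(\eta)+\ell+2+p\log(1/p)$, and $p\log(1/p)\le h_2(p)$.
\end{proof}

A run with oracle $D$ is a reweighted blind run:
\[ \Pr[R^D(z)=1]=\Exp_z\Big[o\prod_{j=1}^q\Big(1-\frac{\theta\, b_j\Lambda(y_j)}{m+2}\Big)\Big]. \]
Expand the product. The terms of degree at least two in $\theta$ contribute at most $(1+\theta)^q-1-q\theta\le(q\theta)^2$ in absolute value. Thus
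\[ \Big|\Pr[R^D(z)=1]-\Exp_z[o]+\frac{q\theta}{m+2}\Exp_z[c\Lambda(y)]\Big|\le(q\theta)^2 . \]
Write $c=\mathbf 1[c=1]-\mathbf 1[c=-1]$, apply Claim~\ref{clm:entropy}, and average over $X_1$ and over $X_0$. This gives
\[ |\Adv_X(R^D)|\le g_0+\frac{q\theta}{m+2}\,(g_1+g_{-1}+2\ell+6)+2(q\theta)^2 . \]
We combine this with Definition~\ref{def:loss} and Claim~\ref{clm:advB}, and divide by $q\theta/(m+2)=1/(2(m+2)^2)$:
\[ \frac{\sigma-2}{2qL}\le2(m+2)^2(g_0+\nu)+g_1+g_{-1}+2\ell+7 . \]
The left side is at least $15\ell-1\ge2\ell+12$, and $2(m+2)^2\nu\le1$ for large $n$. Hence $2(m+2)^2g_0+g_1+g_{-1}\ge4$. So $g_1\ge1$, or $g_{-1}\ge1$, or $g_0\ge1/(2(m+2)^2)$. \qed

\subsection{Proof of Lemma~\ref{lem:toprf}}

After renaming $X_0$ and $X_1$ if necessary, assume that $\Exp\,h(X_1)-\Exp\,h(X_0)\ge\delta$, where $1/\poly(n)\le\delta\le1$. Let $C$ use $u\ge1$ coins, so that $h(z)\in[0,u]$. Set
\[ k=\lceil8nu^2/\delta^2\rceil,\quad k'=n(ku)^2,\quad w=k'ku,\quad\theta_0=k(\Exp\,h(X_0)+\delta/2),\quad\theta=\lceil k'\theta_0\rceil\le w . \]
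For $\bar z=(z_1,\ldots,z_k)$ and $W\in\B^w$, let $S=S(\bar z,W)$ consist of $k'$ outputs of each of the circuits $C(z_i,\cdot)$, using disjoint parts of $W$ as coins. A \emph{parameter} is a triple $P=(\bar z,g_1,g_2)$, where $g_1$ and $g_2$ are pairwise independent hash functions with $\theta$ and $w-\theta+1$ output bits. Define
\[ \Gamma_P(W)=(g_1(S),g_2(W))\in\B^{w+1},\qquad Z_P=(g_1(S(\bar z,U_w)),U_{w-\theta+1}). \]

\begin{claim}\label{clm:modes}
If $\bar z\from X_0^k$, then $(P,\Gamma_P(U_w))$ is $O(2^{-n})$-close to $(P,Z_P)$. If $\bar z\from X_1^k$, then $(P,Z_P)$ is $O(2^{-n})$-close to $(P,U_{w+1})$. For $Q$ independent samples with the same $P$, both statements hold with distance $O(Q2^{-n})$.
\end{claim}

\begin{proof}
By Hoeffding's inequality, except with probability $2e^{-n}$, the sum $\sum_ih(z_i)$ is within $k\delta/4$ of its mean. As $k\delta/4\ge2$, it is then at most $\theta_0-2$ in the first case and at least $\theta_0+2$ in the second. Fix such a $\bar z$.

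For a random outcome $v$ of $S$, the quantity $\log(1/\Pr[S=v])$ is a sum of $k'$ independent variables in $[0,ku]$, each with mean $\sum_ih(z_i)$. Except with probability $2e^{-2n}$, it is at most $k'\theta_0-k'$ in the first case and at least $k'\theta_0+k'$ in the second.

In the first case, given such an outcome, $W$ is uniform over at least $2^{w-\theta+k'}$ strings. In the second case, $S$ is $O(2^{-n})$-close to a source with min-entropy $\theta+k'-2$. Since $k'\ge64n$, the leftover hash lemma applied to $g_2$ and to $g_1$, respectively, gives the first two statements. The third follows because, for each fixed $P$, distance is subadditive over independent samples.
\end{proof}

\paragraph{The function.}
The key consists of a label for the root of a binary tree of depth $n$, uniform in $\B^w$, and the coins for $nw$ independent parameters $P_1,\ldots,P_{nw}$, each with $\bar z\from X_0^k$. At a node of depth $d<n$ with label $s_0$, compute $(s_e,\beta_e)=\Gamma_{P_{dw+e}}(s_{e-1})$ for $e=1,\ldots,w$, where $\beta_e$ is a bit. The two children get the labels $s_w$ and $(\beta_1,\ldots,\beta_w)$. The value on $x\in\B^n$ is the first bit of the label of leaf $x$. We call the applications of $\Gamma_{P_j}$ \emph{layer $j$}.

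\paragraph{The reduction.}
In hybrid $j$, every application in layers $1,\ldots,j$ returns a fresh uniform string. Hybrid $0$ is the keyed function and hybrid $nw$ is a random function. In hybrid $j-1$, the inputs to layer $j$ at different nodes are independent and uniform, and they are used nowhere else. An adversary with $Q$ queries triggers at most $Q$ applications in each layer.

On challenge $z$, the reduction chooses $j\from[nw]$ and $i\from[k]$. It builds $P_j$ from the tuple $\bar z$ that has $i-1$ samples of $X_1$, then $z$, then $k-i$ samples of $X_0$. It samples the other parameters as in the key. It runs the adversary once and evaluates the tree lazily. Layers below $j$ return uniform strings, layer $j$ returns independent samples of $Z_{P_j}$, and later layers are computed honestly. It outputs the adversary's answer.

By Claim~\ref{clm:modes}, this simulation is $O(Q2^{-n})$-close to hybrid $j-1$ when $\bar z\from X_0^k$, and to hybrid $j$ when $\bar z\from X_1^k$. The sums over $i$ and $j$ telescope. So, up to sign and a negligible error, the advantage of the reduction is that of the adversary divided by $L=nwk$. This polynomial does not depend on $Q$. \qed

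\subsection{Proof of Lemma~\ref{lem:gapszk}}

Suppose that $\Exp\,h(X_1)-\Exp\,h(X_0)\ge\delta\ge1/\poly(n)$, where $C$ uses $u$ coins. Let $k=\lceil4/\delta\rceil$. Map $z$ to the pair $(A,U_j)$, where $A$ outputs $k$ independent samples of $C(z,U)$ and $j\from\{0,\ldots,ku\}$. For the problem in Theorem~\ref{thm:ED}, at least $kh(z)-1$ values of $j$ give a yes-instance, and at least $ku-kh(z)-1$ values give a no-instance. Hence
\[ \Pr[\psi(X_1)\in\Pi_Y]+\Pr[\psi(X_0)\in\Pi_N]\ge\frac{ku+k\delta-2}{ku+1}\ge1+\frac1{ku+1}, \]
and we can fix $j$ by averaging. If the gap has the opposite sign, exchange the two circuits in the pair.

Conversely, suppose that $X$ is distinguishable in SZK, and fix the coins of $\psi$ by averaging. Let $A_0,A_1$ be the circuits that Theorem~\ref{thm:SD} gives for $\psi(z)$, and let $B$ be a uniform bit. The mutual information between $B$ and $A_B$ is
\[ J(z)=H(A_B)-H(B,A_B)+1\in[0,1]. \]
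On yes-instances it is at least $1-h_2(2^{-n})$, by Fano's inequality. On no-instances it is at most $2^{-n}$, because $A_0$ and $A_1$ share a common component of weight at least $1-2^{-n}$. Therefore $\Exp\,J(X_1)-\Exp\,J(X_0)\ge1/\poly(n)$. One of the two samplers $A_B$ and $(B,A_B)$ then has an entropy gap. \qed

\appendix
\section{Proof of the upper bound in Theorem~\ref{thm:owp}}\label{app:upper}

We combine the generator of \cite{BM84,Yao82} with Goldreich-Levin decoding \cite{GL89} and a guess-and-randomize step in the spirit of \cite{IN96}. Let $b=\lfloor\ell/100\rfloor$, $n=\lceil\sigma/b\rceil$ and $\delta=\eps/n\ge2^{-\ell/300}$. The seed is a vector $x\in\mathbb F_2^\ell$ and a matrix $S\in\mathbb F_2^{b\times\ell}$. The output is
\[ \big(S,\;Sx,\;Sf(x),\;\ldots,\;Sf^{n-1}(x),\;f^n(x)\big), \]
with $nb-\sigma$ bits dropped.

Let $D$ have advantage $\eps$. Define $D'(z,S,u)$ as follows. It picks $j\from[n]$, fills the first $j-1$ of the $n$ blocks with uniform bits, puts $u$ in block $j$, computes the rest of the output as if $z=f^j(x)$, and queries $D$ once. By the hybrid argument,
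\[ \Pr[D'(f(x),S,Sx)=1]-\Pr[D'(f(x),S,U_b)=1]\ge\delta . \]
For at least a $\delta/2$ fraction of the $x$, this difference is at least $\delta/2$ with $x$ fixed. Fix such an $x$, and let $z=f(x)$.

Let $k=\lceil800/\delta^2\rceil$, which is at most $2^b$. The reduction chooses uniform $A,B\in\mathbb F_2^{b\times\ell}$ and guesses $Ax$ and $Bx$. The guess is correct with probability $2^{-2b}$, independently of $A$ and $B$, and we condition on this event. For $j\in[k]$, let $S_j=A+T_jB$, where $T_j$ is the matrix of multiplication by the $j$th element of $\mathbb F_{2^b}$. The $S_j$ are uniform and pairwise independent, and the reduction knows every $S_jx$.

To find $\langle v,x\rangle$, it chooses independent uniform $c_1,\ldots,c_k\in\mathbb F_2^b$ and computes, for each $g\in\B$,
\[ e_g=\frac1k\sum_{j=1}^kD'(z,\;S_j+c_jv^{T},\;S_jx+g\,c_j). \]
Put $S'=S_j+c_jv^T$, which is uniform and independent of $c_j$. The last argument of $D'$ equals $S'x$ if $g=\langle v,x\rangle$, and equals $S'x+c_j$ otherwise. So the expectations of the two averages differ by at least $\delta/2$, in favor of the correct $g$. By Chebyshev's inequality, each average deviates by $\delta/4$ or more with probability at most $4/(k\delta^2)\le1/200$. Thus the larger average identifies $\langle v,x\rangle$ with probability at least $0.99$.

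The reduction does this for each coordinate of a linear code of dimension $\ell$, length $O(\ell)$ and relative distance $1/20$. By Markov's inequality, with probability at least $\frac12$ at most a $1/50$ fraction of the coordinates are wrong, and then decoding gives $x$. The overall success probability is at least $\delta2^{-2b}/4\ge1/M$. The reduction makes $q=O(\ell k)=O(\frac{\ell}{\eps^2}\lceil\frac\sigma\ell\rceil^2)$ queries to $D$ and at most $qn\le M$ calls to $f$. \qed

\end{document}
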